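\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Ent}{\operatorname{Ent}}
\renewcommand{\refname}{Bibliography}

\begin{document}

\title{Large deviations of random triangulations of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Choose uniformly a triangulation with $n$ triangles and genus $g_n$, marked with letters from a finite alphabet. Its \emph{empirical measure} is the law of the marked triangulation seen from a uniformly chosen root. We prove a large deviation principle for this measure whenever $g_n/n$ converges, which covers the whole range from the sphere to surfaces of maximal genus. The rate function is explicit: an infinite triangulation is cut open along a spanning forest, and one computes the entropy of the resulting tree of triangles. It follows that the free energy exists for every continuous interaction, and that equilibrium states of local interactions are Gibbs measures. On the sphere we also prove the converse, and so obtain the full Gibbs variational principle for random planar triangulations.
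\end{abstract}

\maketitle

\noindent{\it Keywords:} Random triangulation, random planar map, high genus, large deviation principle, process level, specific entropy, unimodular random map, spanning forest, Gibbs variational principle.

\section{Introduction}

The statistical mechanics of lattice systems rests on three general theorems. The empirical field satisfies a large deviation principle whose rate is a specific relative entropy. The free energy exists and is given by a variational formula. The optimisers in this formula are the shift-invariant Gibbs measures, see \cite{G88}. None of these results requires the model to be solvable.

Dembo, M\"orters and Sheffield \cite{DMS05} asked what becomes of this theory when the lattice is itself a random graph, and in particular what should replace specific relative entropy. They answered the question for random plane trees. Bordenave and Caputo \cite{BC15} later found the answer for sparse random graphs, see also \cite{DA19} for marked graphs and \cite{Bo10} for the corresponding theory of free group actions. In all these models the graph is locally a tree, and the counting arguments depend on this.

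The standard model of a random two-dimensional lattice is the uniform triangulation, which is locally far from a tree. Its typical local behaviour is well understood. The local limit was found by Angel and Schramm \cite{AS03} on the sphere, and by Budzinski and Louf \cite{BL21} when the genus is proportional to the size, see also \cite{Li26}. Pattern counts in random planar maps obey laws of large numbers and central limit theorems \cite{DS20,DHW24}. Free energies of decorated planar maps have been computed in solvable cases, see e.g.\ \cite{Ka86,BB11}. The result closest to ours is due to Budzinski \cite{Bu21}, who showed that deviations of pattern frequencies in a planar triangulation are exponentially unlikely, without identifying a rate. To our knowledge, no large deviation principle for the empirical measure was known, even on the sphere.

In this paper we prove such a principle for marked triangulations in every regime of the genus, and we identify its rate function. When the genus is sublinear, the entropy is a limit of entropies per triangle of large tiles, much as on $\mathbb Z^d$. When the genus is linear, the limiting objects are hyperbolic, tiles with small boundary do not exhaust them, and the rate function need not be convex. One formula nevertheless covers all cases. Cut the infinite triangulation along a suitable spanning forest, as one cuts a polyhedron to obtain its net. What remains is a tree of triangles, and the entropy of the triangulation is the Bordenave--Caputo entropy of this tree, marked with the instructions for gluing it back.

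Cutting finite maps along spanning trees goes back to Mullin \cite{Mu67} and to Walsh and Lehman \cite{WL72}. The duality between one-ended forests and spanning trees of infinite planar graphs comes from \cite{BLPS01}, and we rely on the existence theorem for such forests due to Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT21}.

The main difficulty is that the number of triangulations of genus $g$ is $n^{2g}e^{O(n)}$. Local statistics determine the genus only up to $o(n)$, and an error of this size can change the count by a superexponential factor. Hence we cannot simply build approximate models and discard their defects. We arrange every local approximation so that, even where it is wrong, it creates no handle. All remaining corrections are then made with enough freedom of choice to pay for the handles they add.

The results are stated in Section~\ref{statement} and proved in Section~\ref{proofs}.

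\section{Statement of the results}\label{statement}

A \emph{gluing} consists of a finite or countable set of \emph{darts}, a permutation $\sigma$ of the darts whose cycles all have length three, and an involution $\alpha$. The cycles of $\sigma$ are the \emph{triangles}, and the darts are their oriented sides. The two-cycles of $\alpha$ are the \emph{edges}, and its fixed points are the \emph{free} darts. To \emph{unglue} an edge is to make both of its darts free. Components, distances and cycles of a gluing are those of its \emph{dual graph}, whose nodes are the triangles. A gluing is a \emph{tree} if this graph is one.

The orbits of $\sigma\circ\alpha$ are called \emph{contours}. A contour containing free darts is a \emph{hole}, and the number of these darts is its \emph{perimeter}. Any other contour is a \emph{vertex}, and its cardinality is its \emph{degree}. If a finite gluing $P$ has $|P|$ triangles, $E(P)$ edges, $z(P)$ contours and $c(P)$ components, its genus is defined by
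\begin{equation}\label{euler}
|P|-E(P)+z(P)=2c(P)-2g(P).
\end{equation}
An infinite gluing is \emph{planar} if all its finite subgluings have genus zero.

A \emph{triangulation} is a connected gluing without free darts. Its vertices and edges form the \emph{primal graph}, which may have loops, multiple edges and vertices of infinite degree. The darts of our gluings carry marks from a finite alphabet $\cX$, and $|\cX|=1$ is allowed. For even $n$ and $0\le g\le (n+2)/4$, let $\cT_{n,g}$ be the set of marked triangulations with $n$ triangles, genus $g$ and a root dart, up to isomorphism.

Let $\Omega$ be the set of isomorphism classes of connected marked gluings with a root dart $\rho$. A function on $\Omega$ is \emph{local} if it depends only on a ball of fixed radius around the root triangle, including the marks and the information which darts are free. The local functions generate a compact metrisable topology. Let $\cM$ be the space of probability measures on $\Omega$ with the weak topology. The \emph{empirical measure} of a finite marked gluing $P$ is
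$$L_P=\frac1{3|P|}\sum_d\delta_{(P,d)}\in\cM,$$
where $(P,d)$ is the component of the dart $d$, rooted at $d$.

A measure is \emph{invariant} if it is preserved by moving the root to $\sigma\rho$ and by moving it to $\alpha\rho$. Such measures are unimodular and satisfy the mass transport principle \cite{AL07}. Let $\cM_\infty$ be the closed set of invariant measures carried by infinite triangulations. Writing $\deg\rho$ for the degree of the vertex containing $\rho$, we put
$$\theta(\mu)=\frac14-\frac32\int\frac{d\mu}{\deg\rho},\qquad
\cM_\theta=\{\mu\in\cM_\infty:\theta(\mu)=\theta\}.$$
Up to sign and normalisation, $\theta(\mu)$ is the average curvature of \cite{AHNR18}. It is continuous on $\cM_\infty$, and we shall see that it takes values in $[0,\frac14]$.

From now on $n\to\infty$ through even integers, $0\le g_n\le(n+2)/4$, and $g_n/n\to\theta\in[0,\frac14]$. For $O\subset\cM$ let
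$$N_n(O)=\lambda_n^{-2g_n}\,\#\{M\in\cT_{n,g_n}:L_M\in O\},\qquad\mbox{where }\lambda_n=3n/e.$$

\begin{theorem}\label{main}
There is a function $s:\cM_\infty\to[-\infty,\infty)$, not depending on the sequence $(g_n)$, such that for every $\mu\in\cM_\theta$,
\begin{equation}\label{local}
\inf_{O\ni\mu}\liminf_{n\to\infty}\frac1n\log N_n(O)=\inf_{O\ni\mu}\limsup_{n\to\infty}\frac1n\log N_n(O)=s(\mu),
\end{equation}
where $O$ ranges over open sets. The maximum $S(\theta)$ of $s$ on $\cM_\theta$ is finite. If $M$ is uniformly distributed on $\cT_{n,g_n}$, then $L_M$ satisfies a large deviation principle in $\cM$ with speed $n$ and good rate function
$$I_\theta(\mu)=\begin{cases}S(\theta)-s(\mu)&\mbox{if }\mu\in\cM_\theta,\\ \infty&\mbox{otherwise.}\end{cases}$$
\end{theorem}

The constant $S(\theta)$ can be read off from the enumeration in \cite[Theorem~3]{BL21}, which our proofs do not use. For instance, $S(0)=3\log|\cX|+\frac12\log(12\sqrt3)$.

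To describe $s$ we first recall the entropy of a random tree. Let $\nu$ be an invariant measure on gluings marked by a finite alphabet, and suppose it is carried by trees. For $r\ge1$ let $A_r$ be the rooted ball of radius $r$ around the root triangle. If $\rho$ is free put $B_r=\partial$. Otherwise let $B_r$ be the union of the balls of radius $r-1$ around the triangles of $\rho$ and $\alpha\rho$, rooted at $\rho$. Define
\begin{equation}\label{Fdef}
F_r(\nu)=-\sum_a\nu\{A_r=a\}\log\nu\{A_r=a\}+\frac32\sum_{b\ne\partial}\nu\{B_r=b\}\log\nu\{B_r=b\}.
\end{equation}
This sequence is nonincreasing, see Lemma~\ref{trees}, and we denote its limit by $\Phi(\nu)$. If $\nu$ is not carried by trees we put $\Phi(\nu)=-\infty$. Up to normalisation, $\Phi$ is the entropy of \cite{BC15}, or the $f$-invariant of \cite{Bo10}, adapted to gluings.

Now let $M$ have law $\mu\in\cM_\infty$. A marking or a set of edges is \emph{equivariant} if its value at each dart $d$ is a fixed measurable function of $(M,d)$. We call $M$ \emph{rigid} if it has no nontrivial automorphism preserving the marks, and we call $\mu$ rigid if this holds almost surely. An equivariant subgraph $T$ of the primal graph is a \emph{cut} if almost surely one of the following holds.
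\begin{itemize}
\item[(a)] $T$ has an orientation without oriented cycles in which every vertex of finite degree has exactly one outgoing edge, vertices of infinite degree have none, and every edge can be reached from only finitely many vertices.
\item[(b)] $M$ is rigid, its primal graph is locally finite and two-ended, and $T$ is a two-ended spanning tree.
\end{itemize}
When all degrees are finite, (a) says that $T$ is a spanning forest of one-ended trees. The \emph{net} $U$ is obtained from $M$ by ungluing the edges of $T$. A \emph{coding} is an equivariant marking $y$ by a finite alphabet such that, conversely, the marks and the edges of $M$ are almost surely equivariant functions of $(U,y)$. In case (a) it is enough to record the original marks and, on each free dart, the direction of its edge. The two directions then behave like opening and closing brackets along the contours of $U$.

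Finally, let $\mu^+$ be obtained from $\mu$ by adding independent fair bits to the marks of the darts.

\begin{theorem}\label{formula}
Let $\mu\in\cM_\infty$. For every cut and every coding, the law $\nu$ of the marked net $(U,y)$ satisfies
$$s(\mu)=\Phi(\nu).$$
Cuts and codings exist whenever $\mu$ is rigid. For general $\mu$, the measure $\mu^+$ is rigid and $s(\mu)=s(\mu^+)-3\log2$. If $s(\mu)>-\infty$, then $M$ is almost surely planar.
\end{theorem}

\noindent{\bf Remarks:}

\noindent$\bullet$ In particular, $\Phi(\nu)$ does not depend on the cut, although different cuts give different trees. A related invariance, for actions of free groups under bounded orbit equivalence, is proved in \cite{BoL22}.

\noindent$\bullet$ If $\mu_1,\mu_2\in\cM_\infty$ are mutually singular and $t_1,t_2>0$ add up to one, the formula gives
\begin{equation}\label{mix}
s(t_1\mu_1+t_2\mu_2)=\sum_{i=1}^2t_i\big(s(\mu_i)+2\theta(\mu_i)\log t_i\big),
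\end{equation}
see Section~\ref{s-end}. Taking the same random triangulation with two different constant markings, we find that $I_\theta$ is not convex when $\theta>0$ and $|\cX|\ge2$. The rate functions for trees in \cite{DMS05} are convex.

\medskip
For one-ended triangulations there is a version of the formula that involves no choices. Let $p_k$ be the $k$-step return probability of simple random walk on the primal graph, started at the vertex of $\rho$. The tree entropy of Lyons \cite{Ly05}, normalised per triangle, is
$$\mathbf h(\mu)=3\int\frac1{\deg\rho}\Big(\log\deg\rho-\sum_{k\ge1}\frac{p_k}k\Big)\,d\mu.$$

\begin{cor}\label{wusf}
Suppose that $\mu\in\cM_\infty$ and that the primal graph is almost surely locally finite and one-ended. Unglue $M$ along its wired uniform spanning forest, oriented towards infinity, and let $\nu$ be the law of the result with the original marks and the directions recorded. Then $s(\mu)=\Phi(\nu)-\mathbf h(\mu)$.
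\end{cor}

For $\theta=0$, and so in particular on the sphere, $s$ is also a specific entropy in the classical sense. A \emph{sequence of tilings} is a sequence of equivariant edge sets $J_k$ such that ungluing $J_k$ leaves only finite components, and the root edge lies in $J_k$ with probability tending to zero. Let $\mu_k$ be the law of the rooted component of $\rho$, and put
$$\Ent(\mu_k)=-\sum_t\frac{\mu_k(t)\log\mu_k(t)}{|t|},$$
where $t$ ranges over the finite elements of $\Omega$.

\begin{theorem}\label{planar}
We have $s\ge0$ on $\cM_0$, so that $I_0$ is finite exactly on $\cM_0$. Every rigid $\mu\in\cM_0$ has a sequence of tilings, and every such sequence satisfies $s(\mu)=\lim_{k\to\infty}\Ent(\mu_k)$.
\end{theorem}

We turn to interacting models. For continuous $f:\Omega\to\mathbb R$ let
$$H_f(P)=\sum_df(P,d),\qquad Z_n(f)=\sum_{M\in\cT_{n,g_n}}e^{H_f(M)},$$
and let $\mathbb P_n^f$ give probability $e^{H_f(M)}/Z_n(f)$ to $M\in\cT_{n,g_n}$. The interaction may involve both the marks and the geometry, so a Gibbs property has to allow both to be resampled.

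For finite $t\in\Omega$ write $t\subset M$ if there is an injection of the darts of $t$ into those of $M$ that preserves the root, $\sigma$, the marks and the edges of $t$. A \emph{patch} is a finite $t\in\Omega$ of genus zero whose root is free. Two patches are \emph{similar} if they have equally many triangles and come with a bijection between their free darts that preserves the root, the holes and the cyclic order on each hole. If $t$ and $t'$ are similar, replacing $t$ by $t'$ defines a bijection $M\mapsto M'$ from $\{t\subset M\}$ to $\{t'\subset M\}$. For local $f$ the difference $\Delta(M)=H_f(M')-H_f(M)$ makes sense for infinite $M$, as all but finitely many terms cancel. We call $\mu\in\cM_\infty$ a \emph{Gibbs measure} for $f$ if, for all similar patches and all Borel sets $A\subset\{t\subset M\}$,
\begin{equation}\label{dlr}
\mu\{M':M\in A\}=\int_Ae^{\Delta}\,d\mu.
\end{equation}

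\begin{theorem}\label{gibbs}
For every continuous $f$,
$$\lim_{n\to\infty}\frac1n\log\big(\lambda_n^{-2g_n}Z_n(f)\big)=S_f(\theta):=\max_{\mu\in\cM_\theta}\Big\{s(\mu)+3\int f\,d\mu\Big\}.$$
Under $\mathbb P_n^f$ the empirical measure satisfies a large deviation principle with speed $n$ and the good rate function equal to $S_f(\theta)-s(\mu)-3\int f\,d\mu$ on $\cM_\theta$ and infinite elsewhere. If $f$ is local, every maximiser is a Gibbs measure for $f$. If moreover $\theta=0$, the maximisers are exactly the Gibbs measures in $\cM_0$.
\end{theorem}

\noindent{\bf Examples:}

\noindent$\bullet$ Let $\cX=\mathbb Z/q\mathbb Z$, and let the spin of a triangle be the sum of its three marks. Every finite-range interaction between these spins with finite energies, such as the Potts model in an external field, corresponds to a local $f$.

\noindent$\bullet$ Let $\cX=\{0,1\}$ and call an edge open if its two marks agree. The number of open clusters of the primal graph is the sum, over all darts, of the reciprocal of the total degree of the dart's cluster. This summand is continuous. Hence the large deviation principle and the free energy formula hold for triangulations weighted by the random-cluster model, for all $q>0$ and all positive edge weights.

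\noindent$\bullet$ By contraction, the degree distribution of a uniform triangulation, as a measure on $\mathbb N\cup\{\infty\}$, satisfies a large deviation principle. So do the joint frequencies of any finite list of patterns.\hfill$\diamond$

\medskip
The proofs are arranged as follows. Section~\ref{s-count} contains two counting lemmas. The first counts gluings that look locally like a given tree, and the second completes gluings to triangulations of prescribed size and genus. Section~\ref{s-cuts} constructs cuts and codings. The upper and lower bounds are proved in Sections~\ref{s-upper} and~\ref{s-lower} and combined in Section~\ref{s-end}. Theorems~\ref{planar} and~\ref{gibbs} are proved in Sections~\ref{s-planar} and~\ref{s-gibbs}.

\section{Proof of the large deviation and variational principles}\label{proofs}

\subsection{Counting and completing gluings}\label{s-count}

Gluing two free darts multiplies $\sigma\circ\alpha$ by a transposition. By \eqref{euler} there are three possibilities.
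\begin{itemize}
\item If the darts lie on the same hole, this contour splits and the genus is unchanged.
\item If they lie in different components, two contours merge and the genus is unchanged.
\item If they lie on different holes of one component, two contours merge and the genus increases by one.
\end{itemize}
Hence a pairing of free darts of a connected gluing preserves the genus if and only if it is \emph{noncrossing}, meaning that each pair lies on one hole and no two pairs interlace. A given set of $j$ free darts has at most $2^j$ noncrossing perfect pairings.

Unless they are said to be rooted, finite gluings are from now on \emph{labelled}: the darts are $\{1,\ldots,m\}\times\mathbb Z/3\mathbb Z$, and $\sigma$ adds one to the second coordinate. Put
\begin{equation}\label{kappa}
\kappa(P)=|P|-c(P)+2g(P)=E(P)-z(P)+c(P)\le E(P).
\end{equation}
Each element of $\cT_{n,g}$ corresponds to $(n-1)!\,3^{n-1}$ labelled triangulations rooted at $(1,0)$. Therefore
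\begin{equation}\label{lab}
N_n(O)=e^{o(n)}\sum_{M:\,L_M\in O}\lambda_n^{-\kappa(M)},
\end{equation}
where the sum is over labelled marked triangulations of size $n$ and genus $g_n$.

Limits and error terms along a sequence of families of gluings are always uniform over the families. We write $\eta(\eps)$ for a bounded function that tends to zero with $\eps$ and may change from line to line. The reciprocals of the sizes of the root's contour and of the root's component are continuous on $\Omega$. So if $|P|=m$ and $L_P\to\mu\in\cM_\infty$, then $P$ has $o(m)$ components and $o(m)$ free darts, and \eqref{euler} gives
\begin{equation}\label{genus}
g(P)=\theta(\mu)m+o(m).
\end{equation}

Our first lemma is the configuration model count of \cite{Bo10,BC15}, which we prove in the normalisation needed here. Give a marked gluing $V$ of $m$ triangles the weight $w(V)=\lambda_m^{-E(V)}$. Let $W_m(O)$ be the total weight of all such $V$ with $L_V\in O$.

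\begin{lemma}\label{trees}
Let $\nu$ be an invariant measure on gluings marked by a finite alphabet $\cY$. If $\nu$ is carried by trees, then $F_r(\nu)$ is nonincreasing in $r$. In all cases,
$$\inf_{O\ni\nu}\liminf_{m\to\infty}\frac1m\log W_m(O)=\inf_{O\ni\nu}\limsup_{m\to\infty}\frac1m\log W_m(O)=\Phi(\nu).$$
\end{lemma}

\begin{proof}
There are at most $(2|\cY|)^{3m}(3m)^E$ marked gluings with $E$ edges. Hence the total weight of all marked gluings is $e^{O(m)}$.

Suppose that $\nu$ is not carried by trees. Then there is $\delta>0$ such that every $V$ with $L_V$ close to $\nu$ contains $\lfloor\delta m\rfloor$ disjoint cycles of bounded length. Unglue one edge of each. The two darts of such an edge remain at bounded distance, so at most $e^{O(m)}$ gluings $V$ give the same result. Thus $W_m(O)\le e^{O(m)}\lambda_m^{-\lfloor\delta m\rfloor}$ for small $O$, as required.

Suppose now that $\nu$ is carried by trees, and fix $r$. Define the \emph{type} of a dart of $V$ as the value of $A_r$ at this dart in the universal cover of the dual graph, free darts remaining free. The type of $d$ determines its mark, the type of $\sigma d$, and the value $b(d)$ of $B_r$. If $d$ is not free, then $b(\alpha d)$ is the \emph{reversal} of $b(d)$, obtained by moving the root across its edge.

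Let $\pi$ be the empirical distribution of the types, and let $m_b$ be the number of darts with $b(d)=b$. There are polynomially many possible $\pi$. By concavity of the entropy $H$, at most $e^{mH(\pi)+o(m)}$ assignments of types compatible with $\sigma$ have distribution $\pi$. Given the assignment, the number of possible involutions is at most
\begin{equation}\label{match}
\prod_{b\ne\partial}(m_b!)^{1/2}=\lambda_m^{E}\exp\Big(\frac{3m}2\sum_{b\ne\partial}\frac{m_b}{3m}\log\frac{m_b}{3m}+o(m)\Big),\qquad E=\frac12\sum_{b\ne\partial}m_b.
\end{equation}
So the gluings whose distribution of types is within $\eps$ of the law of $A_r$ have total weight at most $\exp(m(F_r(\nu)+\eta(\eps)+o(1)))$.

Conversely, assign types from the support of $A_r$, compatibly with $\sigma$, so that each $a$ is used $3m\,\nu\{A_r=a\}+O(1)$ times. By invariance under $\sigma$ there are $e^{mH(A_r)+o(m)}$ such assignments. By invariance under $\alpha$, all but $O(1)$ darts with $b(d)\ne\partial$ can be paired so that partners have reversed values. Leave the others free. The number of these pairings is given by \eqref{match}. In a uniformly chosen one, any $j$ given pairs occur with probability $O(m^{-j})$. Hence at least half of the pairings have only $O(1)$ cycles of length at most $2r+1$.

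Away from the exceptional darts, the branch of depth $j\le r-1$ behind each edge is the one predicted by the assigned types. This follows by induction on $j$, because partners agree on both branches up to depth $r-1$. So for all but $O(1)$ darts the ball of radius $r$ is a tree equal to the assigned type. In particular, each marked gluing arises from only polynomially many assignments. We have produced gluings of total weight $e^{mF_r(\nu)+o(m)}$ whose distribution of balls of radius $r$ tends to that of $\nu$. Comparing with the upper bound for smaller radii gives monotonicity, and letting $r\to\infty$ completes the proof.
\end{proof}

We also note that \emph{ungluing $o(m)$ edges in each member of a family reduces its total weight by at most a factor $e^{o(m)}$}, where equal results are counted once. Indeed, $j$ edges can be added to a gluing $V'$ in at most $\binom{3m}{2j}(3m)^j$ ways, so the preimages of $V'$ have total weight at most
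\begin{equation}\label{unglue}
w(V')\sum_{j\le o(m)}\binom{3m}{2j}e^j=w(V')\,e^{o(m)}.
\end{equation}

The next lemma is the only place where the exact value of $g_n$ has to be achieved.

\begin{lemma}\label{complete}
Let $\mu\in\cM_\theta$. For each large $m$ let $\cP_m$ be a family of marked gluings of $m$ triangles, with $L_P\to\mu$ and with a free dart in every component. If $\theta=0$ assume that $g(P)=0$, and if $\theta=\frac14$ assume that every component has a single contour. Then for every open $O\ni\mu$,
$$\liminf_{n\to\infty}\frac1n\log N_n(O)\ge\liminf_{m\to\infty}\frac1m\log\sum_{P\in\cP_m}\lambda_m^{-\kappa(P)}.$$
\end{lemma}

\begin{proof}
Let $m=n-k$, where $k/n\to0$. By \eqref{genus} we can let this ratio decay so slowly that every $P\in\cP_m$ has $o(k)$ free darts and
$$h:=g_n-g(P)=(\theta+o(1))k.$$
For large $n$ we have $h\ge0$; when $\theta=0$ this follows from $g(P)=0$. Put $c=c(P)$, and add $k$ new isolated triangles with a fixed mark. We complete $P$ in three steps.

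First select one hole in each component of $P$. Attach a new triangle to each selected hole of perimeter one, and to each unselected hole of odd perimeter. This raises these perimeters by one. Then close the unselected holes by noncrossing pairings. We have used $j=o(k)$ new triangles, which can be chosen in $k!/(k-j)!$ ways.

There are now $c+k-j$ components, each with exactly one hole, of perimeter at least two. Fix an entrance dart and an exit dart in each, and join the components into a chain in any of the $(c+k-j)!$ orders. The first two steps together offer at least $k!\,c!$ choices. The result is connected, has genus $g(P)$, and has one hole. The perimeter of this hole is at least $4h$. For $\theta<\frac14$ this holds because it is at least $k-j$. For $\theta=\frac14$ the hole is the only contour, so its perimeter is $n+2-4g(P)\ge4h$.

Finally, fix $4h$ free darts and pair them so that the hole remains a single contour. The number of such pairings is the number of ways to glue a $4h$-gon into a surface of genus $h$. By \cite{WL72} it equals $(4h-1)!!/(2h+1)\ge(2h)!/(2h+1)$. The genus is now $g_n$. The number of remaining free darts is even, and we glue them by a noncrossing pairing.

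The resulting triangulation $M$ determines our choices, except possibly for the starting point of the chain. Since $i!\ge\lambda_n^ie^{-o(n)}$ for $i=o(n)$, the number of completions of $P$ is at least
$$\frac{k!\,c!\,(2h)!}{n(2h+1)}\ge\lambda_n^{k+c+2h}e^{-o(n)}=\lambda_n^{\kappa(M)-\kappa(P)}e^{-o(n)}.$$
All of them satisfy $L_M\to\mu$. Each $M$ arises from at most $e^{o(n)}$ gluings $P$, since $P$ is obtained from $M$ by deleting the last $k$ triangles and ungluing $o(n)$ edges. As $\kappa(P)=O(n)$ and $\lambda_m/\lambda_n\to1$, the claim follows from \eqref{lab}.
\end{proof}

Applying the last two steps to $n$ isolated triangles gives at least $n!\,(2g_n)!/(n(2g_n+1))$ labelled triangulations of genus $g_n$. Consequently,
\begin{equation}\label{total}
N_n(\cM)\ge e^{-O(n)}.
\end{equation}

\subsection{Cuts and codings}\label{s-cuts}

We use the following facts about a locally finite, measure preserving Borel graph with infinite components on a standard probability space. Null sets are ignored.
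\begin{itemize}
\item If no component is two-ended, the graph has a Borel spanning forest whose trees are all one-ended \cite{CGMT21}.
\item If all components are two-ended, the graph is \emph{hyperfinite}: its connectivity relation is an increasing union of Borel equivalence relations with finite classes. A hyperfinite graph admits a Borel choice of a spanning tree in each component, and such trees have at most two ends. See \cite{Ad90}, \cite{KM04} and \cite[Section~8]{AL07}.
\item The mean degree is at least two. If it equals two, then the components are trees with at most two ends and the graph is hyperfinite \cite[Sections~6 and~8]{AL07}.
\end{itemize}

The orientation of a cut in case (a) is unique, since each edge must point away from its side of finite total degree. In case (b) the tree $T$ contains a unique doubly infinite path, the \emph{spine}, and we orient all other edges towards it. In both cases no component of $T$ has finite total degree.

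\begin{lemma}\label{cuts}
Every rigid $\mu\in\cM_\infty$ has a cut. For any $\mu\in\cM_\infty$ and any cut $T$ the following hold.
\begin{itemize}
\item[(i)] The root edge lies in $T$ with probability $2\int(\deg\rho)^{-1}d\mu$. Equivalently, the dual graph of $U$ has mean degree $2+4\theta(\mu)$.
\item[(ii)] $U$ is connected, and a coding exists.
\item[(iii)] If $U$ is a tree, then $M$ is planar.
\end{itemize}
\end{lemma}

\begin{proof}
For rigid $M$ the points $(M,d)\in\Omega$ are distinct. A Borel linear order on $\Omega$ therefore allows us to break all ties equivariantly. We construct $T$ separately on three invariant events.

If $M$ has a vertex of infinite degree, let each vertex of finite degree choose an edge leading closer, in the primal graph, to the set of such vertices. Let each chosen edge send unit mass to the last edge of the oriented path starting with it. By the mass transport principle every edge receives finite mass, so (a) holds.

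If all degrees are finite, represent each vertex by its least dart. The primal graph then becomes a locally finite, measure preserving Borel graph. The first fact above gives (a) where it is not two-ended. Where it is two-ended the second fact gives (b), as a spanning tree has at least as many ends as the graph.

(i) Let each oriented edge send unit mass to its tail, and each spine edge mass $\frac12$ to each endpoint. Vertices of finite degree receive mass one and the others receive nothing. Apply the mass transport principle.

(ii) Let $\{d,d'\}$ be the outgoing edge of a vertex $v$, with $d'\in v$. Label $d$ by `in' and $d'$ by `out'. Consider any gluing between $U$ and $M$ in which this edge is unglued. After $d$, the contour runs through the darts of $v$ in cyclic order until it meets a free one, and $d'$ comes last in this order. Hence
\begin{equation}\label{zip}
\parbox{0.82\textwidth}{the first free dart after $d$ belongs to $v$, and it equals $d'$ once all incoming edges of $v$ have been glued.}
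\end{equation}
The only `out' dart of $v$ is $d'$. So we recover all oriented edges by repeatedly gluing an `in' dart to the next free dart whenever the latter is labelled `out'. These operations never join different components. This proves (ii) in case (a).

In case (b), suppose that $U$ is disconnected, and colour the triangles of one component black and all others white. The edges between the two colours form a nonempty subset of the spine with even degree at every vertex, so they form the whole spine. Take an infinite set of vertices with infinite complement and finite edge boundary $K$. The spine contains an odd number of edges of $K$. However, every black triangle has an even number of sides in $K$, so an even number of edges of $K$ separate the colours. This contradiction shows that $U$ is connected.

It remains to encode the spine. Once the oriented edges are glued, passing from a free dart to the next one moves one step along the spine, in opposite directions on its two sides. Thus one spine edge determines all the others. Measure the distance between darts by the number of applications of $\sigma^{\pm1}$ and of the involution of $U$. Let $\ell$ be the least distance between the two darts of a spine edge. Among the spine edges attaining $\ell$, choose equivariantly a maximal family at mutual distances larger than $\ell$, using \cite[Proposition~4.2]{KST99}, and label their darts by a star. The partner of a starred dart is the nearest other starred dart. The original marks and the three labels form a coding.

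(iii) Consider finite cycles of the dual graph modulo two. The edges around a vertex of finite degree form a cycle that bounds a disc. Adding these cycles over the finite side of an oriented edge $e$ changes the intersection of a given cycle with $T$ exactly by $e$. Adding them over the part of $T$ between two spine edges changes it exactly by these two edges. So every cycle is homologous to one contained in $U$, or in $U$ together with one fixed spine edge. If $U$ is a tree, the first homology modulo two of the surface $M$, with the vertices of infinite degree removed, thus has dimension at most one. A subgluing of positive genus would contain two cycles with intersection number one, and these would be independent.
\end{proof}

In the next two sections we fix $\mu\in\cM_\theta$ with a cut $T$ and a coding $y$. Let $\nu$ be the law of $(U,y)$, which is invariant. Let $\widehat\mu$ be the law of $M$ with $y$ and the indicator of $T$ added to its marks. We repeatedly use that a measurable function on $\Omega$ with countably many values agrees with a local one outside a set of arbitrarily small measure. This applies also to the partner of the root in $M$, which can be specified by a word in $\sigma$ and the involution of $U$.

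\subsection{Proof of the upper bound in Theorem~\ref{main}}\label{s-upper}

\begin{lemma}\label{upper}
$\displaystyle\inf_{O\ni\mu}\limsup_{n\to\infty}\frac1n\log N_n(O)\le\Phi(\nu)$.
\end{lemma}

\begin{proof}
Let $M_n$ be any triangulations of size $n$ with $L_{M_n}\to\mu$. Apply local approximations of $y$ and $T$, with slowly increasing accuracy. This gives markings $y_n$ and edge sets $T_n$ such that the empirical measure of $(M_n,y_n,T_n)$ tends to $\widehat\mu$.

By Lemma~\ref{cuts}(i), the number of edges of $T_n$ differs from the number of vertices of $M_n$ by $o(n)$. Consider the components of $T_n$ as a spanning subgraph of the primal graph. Those of total degree at most $k$ are recognised locally and do not occur under $\widehat\mu$, so there are $o(n)$ of them. There are at most $3n/k$ others. Hence $T_n$ has $o(n)$ components, and so its cycle space has dimension $o(n)$. After changing $o(n)$ edges we may assume that $T_n$ is a spanning tree.

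As the sequence was arbitrary, we have shown the following. For every neighbourhood $\widehat O$ of $\widehat\mu$ there is a neighbourhood $O$ of $\mu$ such that every large triangulation $M_n$ with $L_{M_n}\in O$ has a marking $y_n$ and a spanning tree $T_n$ with joint empirical measure in $\widehat O$.

Unglue $T_n$ to obtain $U_n$. Each ungluing merges two contours, so $U_n$ has a single contour and the same genus as $M_n$. Thus $E(U_n)=\kappa(M_n)$, and $T_n$ is a noncrossing pairing of the free darts of $U_n$.

Fix $\eps>0$ and a neighbourhood $O'$ of $\nu$. Choose a local rule that computes from $(U,y)$ the mark and the partner of the root in $M$, with error probability less than $\eps$. If $\widehat O$ is small enough, then $L_{(U_n,y_n)}\in O'$ and the rule fails at no more than $3\eps n$ darts of $U_n$. Call these darts and their partners bad. Then $M_n$ is determined by $(U_n,y_n)$, the set of bad darts, their marks, and a noncrossing pairing of the free bad darts. By \eqref{lab},
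$$N_n(O)\le e^{\eta(\eps)n+o(n)}\,W_n(O'),$$
and Lemma~\ref{trees} completes the proof.
\end{proof}

\subsection{Proof of the lower bound in Theorem~\ref{main}}\label{s-lower}

\begin{lemma}\label{lower}
For every open $O\ni\mu$ we have $\displaystyle\liminf_{n\to\infty}\frac1n\log N_n(O)\ge\Phi(\nu)$.
\end{lemma}

\begin{proof}
We may assume that $\Phi(\nu)>-\infty$. Then $U$ is almost surely an infinite tree, and $M$ is planar. By Lemma~\ref{trees} there are families $\cV_m$ of gluings of $m$ triangles, marked by the alphabet of $y$, with $L_V\to\nu$ and total weight at least $e^{m\Phi(\nu)-o(m)}$. Their members have $(1+2\theta)m+o(m)$ edges. They have $o(m)$ contours, because all contours of an infinite tree are infinite.

By \eqref{unglue} we are free to unglue $o(m)$ edges in each member. In this way we first give every component a free dart. If $\theta=0$, the cycle space has dimension $o(m)$, and we make every component a tree. If $\theta=\frac14$, we unglue edges whose darts lie on different contours, one at a time, until every component has a single contour.

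We now turn these gluings into approximations of $M$. If $\theta=\frac14$, all degrees are infinite and $T$ is empty; in this case only the marks are decoded below, and no edge is changed. Fix $\eps>0$. In case (a) let $J$ be empty. In case (b) let $J$ be the set of edges of $U$ between different classes of a finite equivalence relation on the triangles, taken far along a sequence witnessing hyperfiniteness. Given an integer $K$, apply the following procedure to $(U,y)$.
\begin{enumerate}
\item Decode the original marks, the pairs of free darts that form $T$, and the set $J$. Unglue $J$.
\item In each component with at most $K$ triangles, glue all decoded pairs contained in it, provided that the result has genus zero.
\item Repeat $K$ times: simultaneously glue all decoded pairs $\{d,d'\}$ of free darts such that $d'$ is the first free dart after $d$ on its contour and is reached within $K$ steps.
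\end{enumerate}
In case (a), by \eqref{zip}, step 3 restores every edge of $T$ whose finite side has total degree at most $K$. In case (b), by planarity, step 2 restores every edge of $T$ whose darts lie in one component of size at most $K$. Since $U$ is connected, we can choose $J$ and then $K$ so that, with probability greater than $1-\eps$, the root is not unglued in step 1 and ends up with its mark and partner in $M$.

The outcome at the root depends only on the data decoded within a distance determined by $K$. We may therefore replace the decoding in step 1 by sufficiently accurate local rules and keep the same bound on the probability. Here two distinct free darts count as a decoded pair if each names the other, and an edge is unglued if one of its darts asks for it.

The procedure is now local and can be applied to any $V\in\cV_m$. Let $V'$ be the gluing after step 1, with the marks of $V$. Let $P$ be the final gluing, with the decoded marks. The decoding may be wrong in many places, but for \emph{every} input steps 2 and 3 preserve the components and the genus. For step 2 this is part of the rule. In step 3 each pair consists of consecutive free darts of a hole, and remains so when other pairs are glued. Hence, by \eqref{kappa},
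\begin{equation}\label{key}
\kappa(P)=\kappa(V')\le E(V').
\end{equation}

Let $\eps\to0$ slowly as $m\to\infty$. Then $V'$ differs from $V$ in $o(m)$ edges. Decorate the darts of $P$ with their marks in $V$ and with the indicator of being free in $V'$. The empirical measure of the decorated gluing tends to $\widehat\mu$. Indeed, for fixed $\eps$ it converges by locality to the law of the output on $(U,y)$. By invariance and a union bound, this output agrees with $(M,y,T)$ on any fixed ball with probability $1-O(\eps)$.

In particular $L_P\to\mu$. In each of the $o(m)$ components of $P$ that has no free dart, undo one of the gluings made in steps 2 and 3. This preserves \eqref{key} and the convergence. The resulting family $\cP_m$ satisfies the hypotheses of Lemma~\ref{complete}.

It remains to bound the number of $V'$ that lead to the same $P$. Under $\widehat\mu$ the decoration is an equivariant function of the marked triangulation. So for every $\delta>0$ some local rule computes the decoration from $P$ at all but $\delta m$ darts, once $m$ is large. The decoration and $P$ determine $V'$. Hence each $P$ comes from at most $e^{o(m)}$ marked gluings $V'$. Together with \eqref{key} and \eqref{unglue} this gives
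$$\sum_{P\in\cP_m}\lambda_m^{-\kappa(P)}\ge e^{-o(m)}\sum_{V'}w(V')\ge e^{m\Phi(\nu)-o(m)},$$
and we conclude by Lemma~\ref{complete}.
\end{proof}

\subsection{Proof of Theorems~\ref{main} and~\ref{formula} and of Corollary~\ref{wusf}}\label{s-end}

Lemmas~\ref{upper} and~\ref{lower} prove \eqref{local}, with $s(\mu)=\Phi(\nu)$, for every cut and coding of a measure $\mu\in\cM_\theta$.

Now let $\mu\in\cM_\infty$ be arbitrary. An automorphism of a connected gluing is determined by the image of one dart. So there are only countably many, each nontrivial one moves every dart, and almost surely none of these preserves independent bits. Thus $\mu^+$ is rigid. Its net is infinite and connected, so Lemma~\ref{cuts}(i) gives $\theta(\mu)\ge0$. The bound $\theta(\mu)\le\frac14$ is obvious.

Suppose that $\mu\in\cM_\theta$. If $O\ni\mu$ is open and $O^+$ is its preimage under forgetting the bits, then $N_n(O^+)=2^{3n}N_n(O)$. Conversely, let $O^+\ni\mu^+$ be any open set. By Chebyshev's inequality there is an open $O\ni\mu$ such that, for large $n$ and $L_M\in O$, at least half of all assignments of bits give an empirical measure in $O^+$. Then $N_n(O^+)\ge2^{3n-1}N_n(O)$. These two relations prove \eqref{local} for $\mu$, with $s(\mu)=s(\mu^+)-3\log2$. Together with Lemma~\ref{cuts} this proves Theorem~\ref{formula}.

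Every limit point of empirical measures of elements of $\cT_{n,g_n}$ lies in $\cM_\infty$, and hence in $\cM_\theta$ by \eqref{genus}. So for $\mu\notin\cM_\theta$ both limits in \eqref{local} equal $-\infty$. As $\cM$ is compact, these local estimates give the large deviation bounds for $N_n$ on all open and closed sets, see \cite[Theorem~4.1.11]{DZ98}. By \eqref{local} the function $s$ is upper semicontinuous on $\cM_\theta$. Hence $n^{-1}\log N_n(\cM)$ converges to its maximum $S(\theta)<\infty$, and $S(\theta)>-\infty$ by \eqref{total}. Dividing by $N_n(\cM)$ proves Theorem~\ref{main}.\qed

\medskip
To obtain \eqref{mix}, add bits and choose cuts and codings for the two measures, with disjoint alphabets. The measures are carried by disjoint invariant sets, so these choices combine to a cut and a coding for the mixture. Under $\nu_i$ the root is glued with probability $\frac23(1+2\theta(\mu_i))$. Hence \eqref{Fdef} gives
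$$F_r(t_1\nu_1+t_2\nu_2)=\sum_it_i\big(F_r(\nu_i)+2\theta(\mu_i)\log t_i\big),$$
and we let $r\to\infty$.

\begin{proof}[Proof of Corollary~\ref{wusf}]
In a one-ended unimodular random graph all trees of the wired uniform spanning forest $T$ are one-ended. This is proved in \cite{Hu18} in the transient case and in \cite{EH23} in the recurrent case. Let $\widetilde\mu$ be the law of $M$ with the indicator of $T$ added to its marks. Then $T$ is a cut for $\widetilde\mu$, and $s(\widetilde\mu)=\Phi(\nu)$ by Theorem~\ref{formula}.

If $L_{M_n}\to\mu$, the primal graphs converge locally and have bounded average degree. By \cite[Theorem~3.2]{Ly05} they have $e^{n\mathbf h(\mu)+o(n)}$ spanning trees. By \cite[Proposition~7.1]{AL07} the expected empirical measure of $M_n$, marked by a uniform spanning tree, tends to $\widetilde\mu$. Lipschitz functions of the edge indicators of a uniform spanning tree satisfy Gaussian concentration \cite{PP14}, so the convergence also holds in probability. By \eqref{local} we get $s(\widetilde\mu)\ge s(\mu)+\mathbf h(\mu)$.

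Conversely, as in the proof of Lemma~\ref{upper}, any markings of $M_n$ whose empirical measures tend to $\widetilde\mu$ differ at only $o(n)$ darts from indicators of spanning trees. This gives the opposite inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{planar}}\label{s-planar}

Let $\mu\in\cM_0$ be rigid. Its net is infinite, connected and of mean degree two, so it is a hyperfinite tree. Hence $M$ is planar and has a sequence of tilings. Take any such sequence. The measures $\mu_k$ are invariant, are carried by gluings of genus zero with free darts, and converge to $\mu$.

A rooted connected gluing of genus zero is described by a tree and a noncrossing partial pairing, so there are $e^{O(\ell)}$ of size $\ell$. It follows that completely ungluing all sufficiently large tiles changes $\Ent(\mu_k)$ arbitrarily little. We may thus assume that each $\mu_k$ has finite support.

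For an unrooted tile $u$ let $a_u$ be its number of automorphisms. By invariance, its $3|u|/a_u$ rootings all have the same mass $q_u$ under $\mu_k$. A gluing of $m$ triangles with $c_u$ components of each type $u$ has empirical measure tending to $\mu_k$ if $c_u=3mq_u/a_u+o(m)$. There are $m!\,3^m/\prod_u(c_u!\,a_u^{c_u})$ such gluings $P$, and $\kappa(P)=m-\sum_uc_u$. By Stirling's formula,
\begin{equation}\label{tiles}
\sum_P\lambda_m^{-\kappa(P)}=e^{o(m)}\prod_u\Big(\frac{3m}{a_uc_u}\Big)^{c_u}=e^{m\Ent(\mu_k)+o(m)}.
\end{equation}
Here leftover triangles are kept isolated. Letting $k\to\infty$ slowly along a subsequence and applying Lemma~\ref{complete}, we get
\begin{equation}\label{tilelow}
s(\mu)\ge\limsup_{k\to\infty}\Ent(\mu_k)\ge0.
\end{equation}
This argument uses only the three properties of $\mu_k$ listed above. So \eqref{tilelow} holds for every $\mu\in\cM_0$, if we define $\mu_k$ by tiling $\mu^+$ and forgetting the bits.

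For the converse let $\mu$ be rigid, take $g_n=0$, and fix $k$. If $L_M$ is close to $\mu$, unglue a local approximation of $J_k$. Then break all components outside the support of $\mu_k$ into single triangles. This gives a gluing $P$ with $L_P$ close to $\mu_k$.

Suppose that $P$ has $c$ components and $b$ free darts. We claim that it extends to at most $c!\,8^b$ planar triangulations. Explore the components one at a time, always following the first free dart, in order of discovery, that leads to a new component. The $c-1$ edges used are determined by the order of the components, the set of exit darts and the set of entrance darts. The remaining edges form a noncrossing pairing. This proves the claim.

Since $\kappa(M)-\kappa(P)=c-1$ and $c!\le\lambda_n^{c-1}$, we infer from \eqref{lab} and \eqref{tiles} that
$$s(\mu)\le\Ent(\mu_k)+3\log8\cdot\mu_k\{\rho\mbox{ is free}\}.$$
The last term tends to zero, which completes the proof.\qed

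\subsection{Proof of Theorem~\ref{gibbs}}\label{s-gibbs}

We have $H_f(M)=3n\int f\,dL_M$. The free energy formula and the large deviation principle therefore follow from Theorem~\ref{main} and Varadhan's lemma \cite[Section~4.3]{DZ98}. Assume from now on that $f$ depends only on the ball of radius $R$.

\begin{lemma}
Every maximiser $\mu\in\cM_\theta$ is a Gibbs measure for $f$.
\end{lemma}

\begin{proof}
Let $t,t'$ be similar patches. By \eqref{euler} they have equally many vertices. A contour of an ambient triangulation that enters the patch through a free dart leaves it at the next free dart of the same hole. So replacing $t$ by $t'$ in a finite triangulation preserves connectedness, size and number of vertices, and hence the genus.

Fix $\ell>2R$. For $M\supset t$ let $u$ consist of the triangles within distance $\ell$ of $t$, with the edges incident to those within distance $\ell-1$. The events $\{u\subset M\}$ partition the triangulations containing $t$, the function $\Delta$ is constant on each of them, and as $\ell$ varies they generate the Borel sets. Let $u'$ be the result of the replacement in $u$, and put $a=\mu\{u\subset M\}$ and $a'=\mu\{u'\subset M\}$. It suffices to show that $a'=e^\Delta a$. By symmetry we need only show that $a'\ge e^\Delta a$ when $a>0$.

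Since $\mu$ is a maximiser, there are families of labelled triangulations with $L_M\to\mu$ that carry a fraction $e^{-o(n)}$ of the total weight $\sum_Me^{H_f(M)}$. Each member contains $(3a+o(1))n$ copies of $u$, and each copy meets a bounded number of others. Let $k=\lfloor\eps n\rfloor$ with $\eps$ small. For a constant $C$ depending only on $u$ and $u'$, and for large $n$, each member has at least $((3a-C\eps)n)^k$ ordered $k$-tuples of disjoint copies.

Replace $t$ by $t'$ in each of these copies, reusing the labels by a fixed rule. This gives a triangulation of the same size and genus, of weight $e^{k\Delta}e^{H_f(M)}$, with an ordered $k$-tuple of copies of $u'$. The operation is injective. The new triangulation contains at most $(3a'+C\eps)n$ copies of $u'$. Comparing total weights gives
$$e^{-o(n)}e^{k\Delta}(3a-C\eps)^k\le(3a'+C\eps)^k.$$
Take $k$th roots, let $n\to\infty$, and then let $\eps\downarrow0$.
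\end{proof}

\begin{lemma}
Every Gibbs measure $\mu\in\cM_0$ is a maximiser.
\end{lemma}

\begin{proof}
Take $g_n=0$. We claim that every patch $t$ with $\ell$ triangles and $b$ free darts satisfies
\begin{equation}\label{patch}
\log\mu\{t\subset M\}\le H_f(t)-\ell S_f(0)+\ell\,\eta(b/\ell).
\end{equation}
As $f$ is bounded we may assume that $b/\ell$ is small, and then $\ell$ is large.

Suppose that $t$ has $j\le b$ holes. Start with a tree of $b+2j$ triangles, which has one hole of perimeter $b+2j+2$. Glue two pairs of consecutive free darts, and then glue $j-1$ noncrossing pairs so as to split the hole into holes with the same perimeters as those of $t$. Call the result $t_0$, give it arbitrary marks, and identify its free darts with those of $t$.

The number $\ell'=\ell-|t_0|$ is even, because $b\equiv\ell$ modulo two. Take any element of $\cT_{\ell',0}$ and unglue an edge that is not a primal loop. This leaves a single hole of perimeter two. Inserting this gluing into a fixed edge of $t_0$ gives a patch $t'$ similar to $t$. The operation changes $H_f$ by $O(b)$, and each $t'$ arises at most polynomially many times in $\ell$. Summing over the distinct patches obtained, we find
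$$\sum_{t'}e^{H_f(t')}\ge Z_{\ell'}(f)\,e^{-O(b+\log\ell)}\ge e^{\ell S_f(0)-\ell\eta(b/\ell)}.$$
By \eqref{dlr}, each of these patches satisfies
$$\mu\{t'\subset M\}\ge\mu\{t\subset M\}\,e^{H_f(t')-H_f(t)-O(b)}.$$
On the other hand, a patch $t'\subset M$ is determined by $M$ and by the positions of its free darts in a breadth-first exploration. Hence $\sum_{t'}\mu\{t'\subset M\}\le\binom{3\ell}b$. These three inequalities prove \eqref{patch}.

By invariance, $\mu\{t\subset M\}$ does not depend on the choice of the root of $t$. So \eqref{patch} applies to the rooted tiles in \eqref{tilelow}, and clearly $\mu_k(t)\le\mu\{t\subset M\}$. Under $\mu_k$, the mean of $H_f(t)/|t|$ is $3\int f\,d\mu_k$, and the mean of $b/|t|$ is $3\mu_k\{\rho\mbox{ is free}\}$, which tends to zero. Therefore
$$s(\mu)\ge\limsup_{k\to\infty}\Ent(\mu_k)\ge S_f(0)-3\int f\,d\mu.$$
This proves the lemma, and with it Theorem~\ref{gibbs}.
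\end{proof}

\end{document}
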